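\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setenumerate[1]{label=(\roman*)}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
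\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}

\title{Finite time blow-up for a one-dimensional defocusing\\ fractional Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\renewcommand{\refname}{Bibliography}
\maketitle

\begin{abstract}
We consider the defocusing cubic equation
\[ i\partial_t u=|D|^\alpha u+|u|^2u \]
on the one-dimensional torus and on the line. Let $\alpha_*\approx0.1945$ be the root in $(0,\frac12)$ of $\alpha^\alpha(1-\alpha)^{1-\alpha}=1-2\alpha$. For every $\alpha$ in an open interval with left endpoint $\alpha_*$, we construct smooth initial data whose solution blows up in finite time, in a self-similar way. The singularity is a solitary wave packet which emits an exponentially small radiation and is driven to infinite frequency by the recoil.\par
\textbf{MSC 2020:} 35B44, 35Q55, 35R11.\par
\textbf{Keywords:} fractional nonlinear Schr\"odinger equation, growth of Sobolev norms, defocusing blow-up, radiating solitary waves.
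\end{abstract}

\section{Introduction}

The solutions of a defocusing Hamiltonian equation stay bounded in the energy space. Whether their higher Sobolev norms can nevertheless tend to infinity, in infinite or even in finite time, is one of the basic questions of the subject \cite{Bo}. We study it for the model of Majda, McLaughlin and Tabak \cite{MMT},
\begin{equation}\label{eq}
i\partial_t u=|D|^\alpha u+|u|^2u,\qquad u(0,\cdot)=u_0,
\end{equation}
where $D=-i\partial_x$, and $x$ belongs to $\T=\R/2\pi\mathbb Z$ or to $\R$. The mass $\|u\|_{L^2}^2$, the momentum $(Du,u)$ and the energy $\frac12(|D|^\alpha u,u)+\frac14\|u\|_{L^4}^4$ are conserved. On the line, the scaling $u\mapsto\lambda^{\alpha/2}u(\lambda^\alpha t,\lambda x)$ preserves both the equation and the $\dot H^{s_c}$-norm, where $s_c:=\frac{1-\alpha}2$. Thus \eqref{eq} is energy-supercritical when $\alpha<\frac12$. Any $u_0\in H^\infty$ has a unique maximal solution with values in $H^\infty$, which can be continued as long as its $L^\infty$-norm is bounded.

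On the torus, Thirouin \cite{Th} proved that smooth solutions are global, with polynomially bounded Sobolev norms, when $\alpha\in(\frac23,1)\cup(1,2)$. For the half-wave equation $\alpha=1$, he obtained the bound $e^{Ct^2}$. He asked whether \eqref{eq} has smooth data with unbounded orbits, and how far below $\frac23$ the polynomial bounds persist. Unbounded orbits were found by G\'erard and Grellier \cite{GG} for the cubic Szeg\H o equation, which is the resonant system of the case $\alpha=1$. Recently Chen \cite{Ch} constructed half-wave solutions of finite regularity with exponential growth. For a quasilinear variant of \eqref{eq} with $\alpha<1$, Maspero and Murgante \cite{MM} obtained growth by a large finite factor. As far as we know, no unbounded orbit of \eqref{eq} has been exhibited for any $\alpha\neq1$.

We show that \eqref{eq} may even develop singularities. The function $\alpha^\alpha(1-\alpha)^{1-\alpha}-1+2\alpha$ is convex on $(0,\frac12]$. It tends to $0$ with slope $-\infty$ as $\alpha\to0$, and is positive at $\frac12$. So there is a unique $\alpha_*\in(0,\frac12)$ such that
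\begin{equation}\label{alphastar}
\alpha_*^{\alpha_*}(1-\alpha_*)^{1-\alpha_*}=1-2\alpha_*,\qquad\text{namely }\ \alpha_*\approx0.1945 .
\end{equation}

\begin{thm}\label{main}
There exists $\alpha^*>\alpha_*$ such that the following holds for every $\alpha\in(\alpha_*,\alpha^*)$. There is $u_0\in\mathcal C^\infty(\T)$ whose solution of \eqref{eq} blows up at a finite time $T>0$. As $t\to T$,
\[
\|u(t)\|_{L^\infty}\sim\frac{C}{\sqrt{T-t}},\qquad
\|u(t)\|_{H^s}\geq c_s\,(T-t)^{-\frac{s-s_c}{\alpha}}\quad\text{for all }s>s_c,
\]
with $C,c_s>0$. The same is true on the line, with $u_0\in\mathcal C_c^\infty(\R)$.
\end{thm}

In particular, the global existence statement of \cite{Th} cannot hold for all $\alpha>0$. Considering functions of one variable, we also get blow-up on $\T^d$ for every $d\geq1$. On the line, $u_0$ can be made arbitrarily small in the energy space by scaling. Our method is perturbative: it gives no explicit value for $\alpha^*$, and we prove nothing about the other exponents $\alpha<\frac12$. These are discussed in Appendix \ref{app}.

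Blow-up for a scalar defocusing Schr\"odinger equation was discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, in dimension at least five, by means of imploding solutions of the compressible Euler equations. There are now periodic examples in high dimension \cite{CGSS,OAI}, and computer-assisted examples down to dimension three \cite{BCGS}. Theorem \ref{main} seems to be the first result of this kind in dimension one. It rests on a different mechanism, which produces an exact self-similar solution on the line.

\begin{thm}\label{profile}
For every $\alpha\in(\alpha_*,\alpha^*)$, there exist $b,\Omega>0$ and a nonzero function $Q$, belonging to $\dot H^{9/20}(\R)\cap\dot H^k(\R)$ for all $k\geq1$, such that
\begin{equation}\label{prof}
(\Omega-|D|^\alpha)Q+ib\Big(y\partial_y+\frac\alpha2\Big)Q=|Q|^2Q .
\end{equation}
The solution in Theorem \ref{main} satisfies, for some $c>0$ and uniformly for $|x|\leq\pi$,
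\[
u(t,x)=\lambda^{\frac\alpha2-i\frac\Omega b}\big(Q(\lambda x)+O(\lambda^{-c})\big),\qquad\lambda=\big(\alpha b(T-t)\big)^{-1/\alpha}.
\]
\end{thm}

Let us describe the mechanism. When $\alpha<1$, the symbol $|\xi|^\alpha$ is concave on $\R_+$, so the envelope of a small wave packet obeys a \emph{focusing} cubic Schr\"odinger equation and can form a soliton. This soliton resonates with one linear wave of negative frequency, and therefore radiates. The radiation carries negative momentum, so the frequency of the soliton has to increase. Such ``quasi-solitons'' are known in the physics literature \cite{ZGPD,PZ}, and Rumpf, Newell and Zakharov \cite{RNZ} proposed their evolution as a mechanism for the energy cascade when $\alpha=\frac12$. Our observation is that, for $\alpha$ close to $\alpha_*$, the loss of mass and the gain of frequency can be made to match the scaling of the equation exactly. The soliton then has an amplitude $\e\approx(\alpha-\alpha_*)^{1/2}$, and the rate $b$ is exponentially small in $1/\e$.

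Several ideas in the proof come from other problems. We separate the soliton from its radiation as Beale \cite{Be} and Amick--Toland \cite{AT} did for generalized solitary waves. We have to show that the exponentially small radiation does not vanish. For a fifth-order KdV equation such a fact is due to Amick and McLeod \cite{AM}; here we derive it from the positivity of the Fourier transform of the soliton. Fixing a self-similar rate through an exponentially small flux is reminiscent of the slightly mass-supercritical focusing equation \cite{MRS,BMR}. Finally, the passage from a profile to finite energy solutions by a finite-codimension argument follows a known scheme \cite{MRRS,Li}, which we carry out in a weighted Wiener algebra.

In Section \ref{s2} we construct the soliton and prove that it radiates. Section \ref{s3} contains the linear estimates. We solve \eqref{prof} in Section \ref{s4}, and construct the blow-up solution in Section \ref{s5}.

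\section{The radiating soliton}\label{s2}

\subsection{Setting}

We write $f(y)=\int\hat f(\xi)e^{iy\xi}d\xi$, so that products correspond to convolutions. We also set $(f,g)=\int f\bar g$, $\jp y=(1+y^2)^{1/2}$, $\check f(\xi)=f(-\xi)$ and $N(f)=|f|^2f$. Until the end of Section \ref{s4}, $\alpha$ lies in a small neighbourhood of $\alpha_*$, and $\e>0$ is small. Constants in $\lesssim$ are independent of $\alpha$, $\e$ and $b$. The notation $A\prec B$ means $A\leq C\e^{-C}B$ for some constant $C$.

Put $\kappa:=\frac12\alpha(1-\alpha)$, $\Omega:=1-\alpha+\kappa\e^2$ and $\Lambda:=y\partial_y+\frac\alpha2$. We are going to solve
\begin{equation}\label{PQ}
PQ=N(Q),\qquad P:=L+ib\Lambda,
\end{equation}
where $L$ is the Fourier multiplier with symbol $L(\xi):=\Omega+\alpha\xi-|\xi|^\alpha$. Then $Q(\cdot+\alpha/b)$ solves \eqref{prof}.

On $\R_+$ the symbol $L$ is convex, with minimum $\kappa\e^2$ at $\xi=1$. On $\R_-$ it has a single zero $-r$, given by $r^\alpha+\alpha r=\Omega$. By \eqref{alphastar},
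\begin{equation}\label{rstar}
r=\frac{\alpha}{1-\alpha}\approx0.24\quad\text{and}\quad L'(-r)=1-\alpha\qquad\text{when }(\alpha,\e)=(\alpha_*,0).
\end{equation}
The distance $d:=1+r$ between the two special frequencies thus lies in $(\frac65,\frac54)$.

Fix a real, even, smooth function $\theta$, supported in a small neighbourhood of $0$, with $\theta(0)=1$. Define $\Theta$ by $\hat\Theta=\frac12\delta_0+\mathrm{p.v.}\,\frac{i\theta(\xi)}{2\pi\xi}$. It is a smooth step, converging rapidly to $1$ at $-\infty$ and to $0$ at $+\infty$. Set
\[ E:=-i\Theta(y)e^{-iry},\qquad\chi:=LE,\qquad\text{so that}\quad\hat\chi(\xi)=\frac{L(\xi)\theta(\xi+r)}{2\pi(\xi+r)} .\]
The function $\hat\chi$ is real, smooth and supported near $-r$. Only the Dirac mass in $\hat E$ contributes to the following imaginary part:
\begin{equation}\label{flux0}
\im(\chi,D^jE)=\tfrac12(-r)^jL'(-r),\qquad j=0,1 .
\end{equation}
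To divide by $L$, we use the operators
\[ \cA F:=\frac{\hat F(-r)}{\hat\chi(-r)},\qquad\widehat{\cG F}:=\frac{\hat F-(\cA F)\hat\chi}{L},\qquad\text{for which}\quad L\cG F+(\cA F)\chi=F. \]

Finally, let $S:=\sqrt2\sech$, which solves $S-S''=S^3$. It is classical \cite{We} that the real-linear operator $H\mapsto H-H''-S^2(2H+\bar H)$, which is self-adjoint on $L^2(\R;\C)$, has kernel $\R\,iS+\R\,S'$.

\begin{prop}\label{sol}
For small $\e$, there exist $\delta\in\R$ and $Q_0$, with $\hat Q_0$ real, depending continuously on $\e$, such that
\[ LQ_0=N(Q_0)-\delta\chi \]
and the following properties hold.
\begin{enumerate}
\item $|Q_0-\e\sqrt\kappa\,e^{iy}S(\e y)|\lesssim\e^2\jp{\e y}^{-1}$. For every $j$, the $W^{1,1}$-norms of $\jp\xi^j\hat Q_0$ and $\jp\xi^j\xi\partial_\xi\hat Q_0$ are $\prec1$. In particular $|\partial^jQ_0|+|\partial^j\Lambda Q_0|\prec\jp y^{-1}$.
\item The mass and the momentum $m_j:=(D^jQ_0,Q_0)$, $j=0,1$, satisfy
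\[ m_0=4\kappa\e\,(1+O(\e^2)),\qquad\frac{m_1}{m_0}=1+\frac{2-\alpha}6\e^2+O(\e^3).\]
\item $0<|\delta|\lesssim e^{-1/\e}$.
\end{enumerate}
\end{prop}

\subsection{Construction of the soliton}

We first prove everything but $\delta\neq0$. Write $\hat Q_0(1+\e\zeta)=\sqrt\kappa f(\zeta)$, with $f$ real, and $\cT(f):=f*f*\check f$. The equation $Q_0=\cG N(Q_0)$ becomes $f=\cG_\e\cT(f)$, where $\cG_\e$ is $\kappa\e^2\cG$ written in the variable $\zeta$. For $|\e\zeta|\leq\frac12$, the operator $\cG_\e$ is the division by
\[ \ell(\zeta):=\frac{L(1+\e\zeta)}{\kappa\e^2}=\jp\zeta^2-\frac{2-\alpha}3\e\zeta^3+O(\e^2\zeta^4),\qquad\ell(\zeta)\gtrsim\jp\zeta^2 .\]
Let $f_0:=\hat S=2^{-1/2}\sech(\pi\zeta/2)$. From $(1-\partial^2)S=S^3$ and $(9-\partial^2)S^3=6S^5$, we get
\begin{equation}\label{ident}
f_0*f_0*f_0=\jp\zeta^2f_0,\qquad3f_0*f_0*(\jp\zeta^2f_0)=\frac{9+\zeta^2}2\jp\zeta^2f_0 .
\end{equation}
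We will also use the elementary bound $(\jp\zeta^if_0)*(\jp\zeta^jf_0)\lesssim\jp\zeta^{i+j+1}f_0$.

The first identity in \eqref{ident} gives $f_0*f_0*(\zeta f_0)=\frac13\zeta\jp\zeta^2f_0$ and $f_0*f_0*f_0'=\jp\zeta^2f_0'+2\zeta f_0$. Hence the odd function $f_1:=\frac{2-\alpha}6(3\zeta f_0+f_0')$ solves $\jp\zeta^2f_1-f_0*f_0*f_1=\frac{2-\alpha}3\zeta^3f_0$. So $f_\e:=f_0+\e f_1$ satisfies
\begin{equation}\label{res}
|\partial^j(\ell f_\e-\cT(f_\e))|\lesssim\e^2\jp\zeta^4f_0\qquad\text{for }|\e\zeta|\leq\tfrac12,\ j=0,1 .
\end{equation}

Fix $\vartheta\in[1,\frac\pi2)$, and let $\cB^k$ be the space of real $W^{k,1}$ functions with the weight
\[ \varpi(\zeta):=\exp\big(\vartheta\min(|\zeta|,d/\e)\big).\]
This weight is submultiplicative, so triple convolution maps $(\cB^1)^3$ to $\cB^3$. Moreover $\|\varpi f\|_{L^\infty}\lesssim\|f\|_{\cB^1}$. We claim that
\begin{equation}\label{Geps}
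\|\cG_\e-\jp\zeta^{-2}\|_{\cB^2\to\cB^1}\lesssim\e|\log\e| .
\end{equation}
For $|\e\zeta|\leq\frac12$, the function $1/\ell-\jp\zeta^{-2}$ and its derivative are $O(\e)$. For $|\e\zeta|\geq\frac12$, outside a fixed neighbourhood of $\xi=-r$, we have $1/\ell=O(\e^2)$ and $\|(1/\ell)'\|_{L^1}=O(\e^2)$. In that neighbourhood, $|1/\ell|\lesssim\e/|\zeta+d/\e|$. There we use Taylor's formula if $|\zeta+d/\e|\leq1$, and otherwise the fact that $\varpi$ is maximal at $-d/\e$. This proves \eqref{Geps}.

Let $Kp:=\jp\zeta^{-2}f_0*f_0*(2p+\check p)$. This operator is compact on the real space $W^{1,1}$. Since no nonzero combination of $iS$ and $S'$ has a real Fourier transform, $I-K$ is injective, hence invertible. As $\vartheta<\frac\pi2$, we have for any $R\geq1$
\[ \|Kp\|_{\cB^1}\leq C_\vartheta R^{-2}\|p\|_{\cB^1}+C_{\vartheta,R}\|p\|_{W^{1,1}} .\]
So $(I-K)^{-1}$ is bounded on $\cB^1$, uniformly in $\e$. For $f=f_\e+p$, the equation reads
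\[ (I-K)p=\big[\cG_\e\cT(f_\e)-f_\e\big]+\big[\cG_\e(\cT(f_\e+p)-\cT(f_\e))-Kp\big].\]
The first bracket is $O(\e^2)$ in $\cB^1$. This follows from \eqref{res} for $|\e\zeta|\leq\frac12$, and from the decay of $f_0$ elsewhere. The second one has Lipschitz constant $O(\e|\log\e|+\|p\|_{\cB^1})$. The contraction principle gives a solution with
\begin{equation}\label{pcrude}
\|p\|_{\cB^1}\leq C_\vartheta\,\e^2 ,
\end{equation}
which is unique in a fixed small ball and continuous in $\e$. We define $Q_0$ with $\vartheta=1$, and set $\delta:=\cA N(Q_0)$. By uniqueness, \eqref{pcrude} then holds for every $\vartheta<\frac\pi2$, once $\e$ is small enough depending on $\vartheta$.

The first estimate in (i) and the upper bound in (iii) follow from \eqref{pcrude}. If $\jp\xi^j\hat Q_0\in W^{1,1}$, then $\jp\xi^j\widehat{N(Q_0)}\in W^{3,1}$. The formula $Q_0=\cG N(Q_0)$ then shows that $\jp\xi^{j+1}\hat Q_0$ and $\jp\xi^j\xi\partial_\xi\hat Q_0$ are in $W^{1,1}$, with polynomial losses in $1/\e$. This gives the rest of (i) by induction. For (ii), we have $m_0=2\pi\kappa\e\int f^2$ and $m_1/m_0=1+\e\int\zeta f^2/\int f^2$. It remains to use
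\[ \int f_0^2=\frac2\pi,\qquad\int\zeta^2f_0^2=\frac13\int f_0^2,\qquad\int\zeta f_0f_1=\frac{2-\alpha}{12}\int f_0^2 .\]

\subsection{The radiation does not vanish}

Suppose that $\delta=0$ along a sequence of parameters $(\alpha,\e)$ with $\e\to0$. Put $q(\eta):=\hat Q_0(1+\eta)$, $\tilde q:=|q|+|\check q|$, $G:=q*q*\check q$ and $a:=\frac\pi{2\e}$. Then
\begin{equation}\label{Lq}
L(1+\eta)\,q(\eta)=G(\eta),\qquad\text{and in particular}\quad G(-d)=0 .
\end{equation}
We will show that $G(-d)>0$. By \eqref{pcrude}, for every $\vartheta<\frac\pi2$,
\begin{equation}\label{crude}
\|\tilde q\,e^{\vartheta\min(|\eta|,d)/\e}\|_{L^\infty}+\e^{-1}\|\tilde q\,e^{\vartheta\min(|\eta|,d)/\e}\|_{L^1}\leq C_\vartheta .
\end{equation}
The point is to obtain upper and lower bounds with the exact exponent $a$.

\medskip\noindent\underline{First step}: there is $\rho_0>0$ such that
\begin{equation}\label{twosided}
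e^{-a|\eta|}\lesssim q(\eta)\lesssim e^{-a|\eta|}\qquad\text{for }|\eta|\leq\rho_0 .
\end{equation}
Let $H_0$ be a large constant, and $H_0\leq H\leq\frac1{4\e}$. Let $w_H(\zeta)$ be equal to $\e^2\jp\zeta^2f_0(\zeta)$ for $|\zeta|\leq H$, and to $w_H(H)$ for $|\zeta|\geq H$. Note that $w_H(H)=\min w_H$. The quantity $M=M(H):=\sup|p|/w_H$ is continuous in $H$. Assume that $\omega:=M\e^2\jp H^2\leq1$.

For $|\e\zeta|\leq\frac12$, we have $\ell p=\cT(f_\e+p)-\cT(f_\e)+O(\e^2\jp\zeta^4f_0)$. The terms containing a factor $p\mathbf 1_{|\zeta|>H}$ are $O(Mw_H(H))$, because the two other factors are bounded in $L^1$. In the remaining terms, one factor is at most $M\e^2\jp\zeta^2f_0$, and the two others are at most $(1+C\e\jp\zeta+\omega)f_0$. By \eqref{ident},
\[ \ell|p|\leq\Big[M\Big(\frac{9+\zeta^2}{2\jp\zeta^2}+C\e\jp\zeta+C\omega\Big)+C\Big]\e^2\jp\zeta^4f_0+CMw_H(H).\]
If $H_0$ is large, and $\e H$ and $\omega$ are small, this gives $|p|\leq(\frac34M+C)w_H$ for $H_0\leq|\zeta|\leq2H$. The same bound holds for $2H\leq|\zeta|\leq\frac1{2\e}$, where $\e^2\jp\zeta^2f_0\leq e^{-H}w_H$. For $|\zeta|\leq H_0$ and for $|\zeta|\geq\frac1{2\e}$, \eqref{pcrude} with $\vartheta=1$ gives $|p|\leq C_1w_H$, where $C_1$ depends on $H_0$ only. It also gives $M(H_0)\leq C_1$.

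Enlarging $C_1$, we have shown that $M\leq\frac34M+C_1$ as long as $\e H$ and $\omega$ are small. By continuity, $M(H)\leq4C_1$ up to $H=\rho_0/\e$, for some small $\rho_0$. Hence $|f-f_0|\leq\frac12f_0$ for $|\zeta|\leq\rho_0/\e$, after decreasing $\rho_0$. This is \eqref{twosided}.

\medskip\noindent\underline{Second step}: upper bounds. For $0\leq s\leq d$, set
\[ \omega_s(\eta):=e^{a\min(|\eta|,s)},\qquad G^*(s):=\sup|G|\,\omega_s .\]
We prove that $G^*(d)\lesssim1$. By \eqref{Lq},
\begin{equation}\label{qG}
\tilde q(\eta)\,\omega_s(\eta)\lesssim\frac{G^*(\min(|\eta|,s))}{\min(1,\,||\eta|-d|)}\qquad\text{for }|\eta|\geq\rho_0 .
\end{equation}
Assume that $\tilde q\lesssim e^{-a|\eta|}$ for $|\eta|\leq\rho$, where $\rho_0\leq\rho\leq\frac9{10}$, and let $\rho\leq s\leq\min(\frac32\rho,d)$. In the convolution defining $G$, call $\eta_1$ the variable of largest modulus. Then
\[ \omega_s(\eta_1+\eta_2+\eta_3)\leq\omega_s(\eta_1)\,\omega_t(\eta_2)\,\omega_t(\eta_3),\qquad t:=\min\big((s-|\eta_1|)_+,|\eta_1|\big)\leq\tfrac34\rho .\]
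We have $\|\tilde q\omega_t\|_{L^2}^2\lesssim t+\e$, by our assumption for $|\eta|\leq\rho$, and by \eqref{crude} with $\vartheta=\frac32$ for $|\eta|>\rho$. When $|\eta_1|>d+1$, we use instead \eqref{qG} and $\|\tilde q\|_{L^1}^2\lesssim\e^2$. Thus
\begin{equation}\label{Gstar}
G^*(s)\lesssim\int_{|\eta|\leq d+1}\tilde q\,\omega_s\,\big((s-|\eta|)_++\e\big)\,d\eta+\e^2G^*(s).
\end{equation}

The region $|\eta|\leq\rho$ contributes $O(1)$. On the rest, the term with $(s-|\eta|)_+$ is $\lesssim\int_\rho^sG^*$, by \eqref{qG}. For the term with $\e$, fix a small $\tau>0$. On the set $||\eta|-d|\leq e^{-\tau/\e}$, \eqref{crude} with $\vartheta$ close to $\frac\pi2$ gives $\tilde q\omega_d\leq C_\tau e^{\tau/2\e}$, so this set contributes $o(1)$. By \eqref{qG}, its complement contributes $O((\tau+\e)G^*(s))$. Therefore
\[ G^*(s)\lesssim1+\int_\rho^sG^*+(\tau+\e)G^*(s),\]
with a constant independent of $\tau$ for $\e$ small enough. Gronwall's lemma gives $G^*(s)\lesssim1$. By \eqref{qG}, our assumption now holds with $\min(\frac32\rho,\frac9{10})$ in place of $\rho$. After a fixed number of iterations we reach $\rho=\frac9{10}$, and then $G^*(d)\lesssim1$.

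The same computation, restricted to $|\eta_1|\geq d-\tau$, proves the following fact.
\begin{equation}\label{outer}
\text{The triples with $\max|\eta_i|\geq d-\tau$ contribute at most $C\tau+o(1)$ to $e^{ad}|G(-d)|$.}
\end{equation}
Here $C$ is independent of $\tau$.

\medskip\noindent\underline{Third step}: positivity. Write $q=q^+-q^-+q^\sharp$, where $q^\sharp:=q\mathbf 1_{|\eta|>d-\tau/2}$, and $q^\pm$ are the positive and negative parts of $q-q^\sharp$. Let $n:=\|q^-\|_{L^1}+\|q^\sharp\|_{L^1}$. Then $G=q^+*q^+*\check q^+ +G_1$, with $\|G_1\|_{L^1}\lesssim\e^2n$ and $\|G_1\|_{L^\infty}\lesssim n$. By \eqref{twosided}, $q^-$ is supported in $\rho_0\leq|\eta|\leq d-\tau/2$, where $L(1+\eta)\geq c_\tau>0$. So $q^-\leq C_\tau|G_1|$, and $\|q^-\|_{L^1}\leq C_\tau\e^2n$. With \eqref{crude} for $\vartheta$ close to $\frac\pi2$, we infer that
\begin{equation}\label{neg}
n\leq2\|q^\sharp\|_{L^1}\leq C_\tau e^{-a(d-3\tau/4)} .
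\end{equation}

Suppose that $q\gtrsim e^{-a|\eta|}$ for $|\eta|\leq\rho$, with $\rho_0\leq\rho\leq\frac12$. If $\rho\leq|\eta|\leq\min(2\rho,\frac12)$, the triples with sum $\eta$ whose entries have the sign of $\eta$ and modulus at most $\rho$ form a set of area $\gtrsim\rho^2$. So $G(\eta)\geq ce^{-a|\eta|}-Cn\gtrsim e^{-a|\eta|}$, and the same lower bound holds for $q(\eta)$. Iterating, we get $q\gtrsim e^{-a|\eta|}$ on $[-\frac12,\frac12]$, with a constant independent of $\tau$.

We finally consider the triples with $\max|\eta_i|<d-\tau$ in $e^{ad}G(-d)$. On this range, $\tilde q\omega_d\leq C_\tau$ by \eqref{qG}. So the terms containing $q^-$ are at most $C_\tau ne^{a(d-\tau)}$, which is $o(1)$ by \eqref{neg}. The remaining term is nonnegative. Since $d<\frac32$, the triples in $[-\frac12,0]^3$ alone give at least some $c>0$, independent of $\tau$. With \eqref{outer},
\[ e^{ad}G(-d)\geq c-C\tau-o(1).\]
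For small $\tau$, this contradicts \eqref{Lq}. Proposition \ref{sol} is proved.\qed

\section{Linear estimates and the outgoing wave}\label{s3}

In this section $0<b\leq e^{-1/\e}$. We set $\gamma:=\frac9{20}\in(s_c,\frac12)$ and $X:=\dot H^\gamma\cap\dot H^1$. Recall that
\begin{equation}\label{alg}
\|\hat f\|_{L^1}\lesssim\|f\|_X\lesssim\|f\|_{H^1},\qquad\|fg\|_X\lesssim\|f\|_{L^\infty}\|g\|_X+\|g\|_{L^\infty}\|f\|_X .
\end{equation}

\subsection{The resolvent}

\begin{lemma}\label{resolv}
The operator $P$ has a right inverse $P^{-1}$ on $X$. If $v=P^{-1}g$ and $\Pi:=\mathbf 1_{|D|\leq1/2}$, then
\[ b\|v\|_X+b^{2/3}\|v\|_{L^\infty}+b^{1/2}\|\Pi v\|_{L^\infty}\lesssim\|g\|_X .\]
Moreover $\partial_yv=v_1+\jp yv_2$, with $b^{2/3}\|v_1\|_{L^\infty}+\|v_2\|_{L^2}\lesssim\|g\|_X$. Finally, for every integer $k\geq1$, $P+ikb$ is invertible on $L^2$, and its inverse has norm at most $2/b$ on $L^2$ and on $\dot H^1$.
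\end{lemma}

\begin{proof}
On the Fourier side, $P=L(\xi)-ib(\xi\partial_\xi+\sigma)$, with $\sigma:=1-\frac\alpha2$. Let $\Phi'(\xi)=L(\xi)/\xi$ on each half-line, and define
\[ \hat v(\xi):=-\frac ib\int_1^\infty t^{\sigma-1}e^{i(\Phi(t\xi)-\Phi(\xi))/b}\,\hat g(t\xi)\,dt .\]
Then $Pv=g$. By Minkowski's inequality, $b(s-s_c)\|v\|_{\dot H^s}\leq\|g\|_{\dot H^s}$ for $s>s_c$. Replacing $\sigma$ by $\sigma-k$ gives the last statement, since the homogeneous solutions $|\xi|^{k-\sigma}e^{-i\Phi/b}$ are not square integrable on a half-line.

For a multiplier $m$, Fubini's theorem gives
\[ |m(D)v(y)|\leq\frac1b\int|\hat g(\eta)|\,|\eta|^{\sigma-1}\Big|\int_0^\eta m(\xi)|\xi|^{-\sigma}e^{i(y\xi-\Phi(\xi)/b)}d\xi\Big|\,d\eta .\]
We have $\xi^2\Phi''=(1-\alpha)|\xi|^\alpha-\Omega$ and $\xi^3\Phi'''+(2-\alpha)\xi^2\Phi''=\alpha\Omega$. So each half-line splits into three intervals, on each of which $|\xi^2\Phi''|\gtrsim1$ or $|\xi^3\Phi'''|\gtrsim1$. The first alternative holds for $|\xi|\leq\frac12$. We apply van der Corput's lemma \cite[Chapter VIII]{St} on dyadic intervals and sum. If $m$ is bounded and of bounded variation, the inner integral is $O(b^{1/3}|\eta|^{1-\sigma})$. If in addition $m$ is supported in $|\xi|\leq\frac12$, it is $O(b^{1/2}|\eta|^{1-\sigma})$. This proves the $L^\infty$ bounds, including the one for $v_1:=m_0(D)\partial_yv$, where $m_0\in\mathcal C_c^\infty$ equals $1$ on $[-2,2]$.

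On the support of $1-m_0$ we have $|L|\gtrsim|\xi|$. We multiply the equation $L\hat v=\hat g+ib(\xi\partial_\xi+\sigma)\hat v$ by $\xi(1-m_0)/L$. This shows that $\xi(1-m_0)\hat v=F_1+\partial_\xi F_2$, with $\|F_i\|_{L^2}\lesssim\|g\|_X+b\|v\|_X\lesssim\|g\|_X$. The bound on $v_2$ follows.
\end{proof}

\subsection{A WKB construction}

At distances of order $1/b$ from the soliton, the wave $E$ is deformed by the dilation term and by its own nonlinearity.

\begin{lemma}\label{wkb}
For $\nu\in[0,1]$, there is $W=W_\nu\in X$ such that $PW=\chi+\nu bN(W)+\mathcal E$, with
\[ \|W\|_{W^{1,\infty}}+b^{1/2}\|W\|_X+b^{-1}\|\mathcal E\|_X\lesssim1,\qquad|W-E|+|\partial_y(W-E)|\lesssim\min(1,b\jp y^2).\]
The derivatives in $\nu$ of $W$, $\mathcal E$ and $W-E$ satisfy the same bounds.
\end{lemma}

\begin{proof}
The function $\Phi'=L/\xi$ decreases from some $Y_1>0$ to $-\infty$ on $[-\frac12,0)$. Let $k:(-\infty,Y_1]\to[-\frac12,0)$ be its inverse, so that $L(k(Y))=Yk(Y)$ and $k(0)=-r$. Set
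\[ \varphi(Y):=\int_0^Yk,\qquad c(Y):=L'(k)-Y=k\,\Phi''(k)>0 .\]
Then $ck'=k$, and $|k|$ and $c$ are elliptic symbols in $Y$, of orders $-1$ and $1$. Consider the transport equation
\[ \mathcal La:=-i\Big(ca'+\frac{c'}2a+\frac{1-\alpha}2a\Big)=\nu|a|^2a,\qquad a(0)=1 .\]
Its solution is given by $c|a|^2=\mathrm{const}\cdot|k|^{\alpha-1}$ and $c\,(\arg a)'=\nu|a|^2$. Hence $a$ and $\partial_\nu a$ are symbols of order $-\alpha/2$.

Take a partition of unity $\sum_{n\geq0}\beta_n=1$ on $(-\infty,Y_1/2]$, where $\beta_0$ is compactly supported in $[-2,Y_1)$, and $\beta_n=\beta(2^{-n}\cdot)$ is supported in $Y\leq-1$ for $n\geq1$. Define
\[ Z_n(y):=-i(\beta_na)(by)\,e^{i\varphi(by)/b},\qquad W:=\Theta Z_0+\sum_{n\geq1}Z_n .\]
The pointwise bounds are clear.

Let $\tilde a$ be smooth and compactly supported, and let $\tilde\varphi$ be a smooth real phase such that $\tilde k=\tilde\varphi'$ does not vanish near $\supp\tilde a$. By non-stationary phase, the Fourier transform of $\tilde a(by)e^{i\tilde\varphi(by)/b}$ is $O(b^\infty\jp\xi^{-\infty})$ outside a compact subset of $\R\setminus\{0\}$. So $\omega(\xi)=|\xi|^\alpha$ may be replaced by a smooth compactly supported symbol, and the usual stationary phase expansion (see e.g.\ \cite{Zw}) gives
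\[ |D|^\alpha\big(\tilde a(by)e^{i\tilde\varphi(by)/b}\big)=\Big(\omega(\tilde k)\tilde a-ib\big(\omega'(\tilde k)\tilde a'+\tfrac12\omega''(\tilde k)\tilde k'\tilde a\big)\Big)(by)\,e^{i\tilde\varphi(by)/b}+O_{H^1}(b^{3/2}).\]
After the dilation $y=2^ny'$, each $2^{n\alpha/2}Z_n$ is of this form, uniformly in $n$. Undoing the dilation multiplies the $X$-norm by at most $2^{n(1/2-\gamma)}$. The other terms of $P$ are differential, and are computed exactly. We obtain $\|Z_n\|_X\lesssim b^{-1/2}2^{-n(\gamma-s_c)}$, and
\[ PZ_n=-ib\,\mathcal L(\beta_na)(by)\,e^{i\varphi(by)/b}+O_X\big(b^{3/2}2^{-n(\gamma-s_c)}\big).\]
We sum over $n$. Since $\Theta-\mathbf 1_{y<0}$ decays rapidly,
\[ PW=\nu bN(W)+[L,\Theta]Z_0+O_X(b).\]

In the commutator, we may again replace $L$ by a smooth compactly supported symbol $L_1$, equal to $L$ on a neighbourhood of $k([-2,Y_1])+\supp\theta$. The kernel of $[L_1,\Theta]$ is then a Schwartz function of both variables. As $Z_0=-ie^{-iry}+O(b\jp y^2)$ and $L_1(-r)=0$, we get $[L_1,\Theta]Z_0=L_1E+O_{H^1}(b)=\chi+O_{H^1}(b)$. The whole computation can be differentiated in $\nu$.
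\end{proof}

\subsection{The linearized equation near the soliton}

Let $R:=b^{-1/2}$ and $\psi_R:=\psi(\cdot/R)$, where $\psi$ is a smooth real cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We set
\[ \cV w:=2|Q_0|^2w+Q_0^2\bar w,\qquad e_1:=ie^{iy}S(\e y),\qquad e_2:=e^{iy}S'(\e y),\]
and $\tn h:=\|\Lambda h\|_{H^1}+\|\jp yh\|_{W^{1,\infty}}$.

\begin{lemma}\label{local}
If $\jp y^2F\in H^1$, there is a unique $(h,A,\lambda_1,\lambda_2)\in H^2\times\C\times\R^2$ such that $\re(h,e_j)=0$ for $j=1,2$, and
\begin{equation}\label{loceq}
Lh+A\chi=\psi_R\cV(h+AE)+F+\lambda_1e_1+\lambda_2e_2 .
\end{equation}
It satisfies
\[ \|h\|_{H^2}+|A|+|\lambda_1|+|\lambda_2|\prec\|\jp yF\|_{H^1},\qquad\tn h\prec R^{1/2}\|\jp yF\|_{H^1}+\|\jp y^2F\|_{H^1}.\]
If $F=\chi$, then $A=1+O(\e^{1/2})$.
\end{lemma}

\begin{proof}
Equation \eqref{loceq} means that $h=\cG\tilde F$ and $A=\cA\tilde F$, where $\tilde F$ is its right-hand side. Division by $L$ costs one derivative in $\xi$ near $-r$, by Hardy's inequality, and gains one power of $\xi$ at infinity. Near $0$, $L'$ is integrable and $\xi L'$ is bounded. Hence
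\begin{equation}\label{Gb}
\|\cG F\|_{H^{k+1}}\prec\|\jp yF\|_{H^k}\quad(k=0,1),\qquad\tn{\cG F}\prec\|\jp y^2F\|_{H^1}.
\end{equation}
More precisely, write $\cG=\cG_1+\cG_2$, with $\cG_1:=\mathbf 1_{|D-1|\leq1/2}L^{-1}$. Then $\|\cG_1F\|_{L^2}\lesssim\e^{-2}\|F\|_{L^2}$, and $\|\cG_2F\|_{L^2}+|\cA F|\lesssim\|\jp yF\|_{L^2}$. Since $|Q_0|^2\lesssim\e^2\jp{\e y}^{-2}$,
\[ \|\jp y\psi_R\cV h\|_{L^2}\lesssim\e\|h\|_{L^2},\qquad\|\jp y\psi_R\cV E\|_{L^2}\lesssim\e^{1/2},\qquad\|\cG\psi_R\cV E\|_{L^2}\lesssim\e^{-1/2}.\]

Change the unknown by $h=e^{iy}H(\e y)$, and let $\e\to0$. The operator $\cG\psi_R\cV$ converges in norm on $L^2$ to the compact operator $H\mapsto(1-\partial^2)^{-1}S^2(2H+\bar H)$. The functions $\kappa\e^2\cG e_1$ and $\kappa\e^2\cG e_2$ converge to $(1-\partial^2)^{-1}iS$ and $(1-\partial^2)^{-1}S'$. The limiting problem for $H$ and the two multipliers, with the two orthogonality conditions, is an isomorphism, by the Fredholm alternative and the description of the kernel recalled in Section \ref{s2}. So for given $A$ and $F$, the equation $h=\cG\tilde F$ has a unique solution, and
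\[ \|h\|_{L^2}+\e^{-5/2}(|\lambda_1|+|\lambda_2|)\lesssim\e^{-1/2}|A|+\|\cG F\|_{L^2}.\]
The remaining real-linear equation $A=\cA\tilde F$ then reads
\[ A=\cA F+O\big(\e^{1/2}|A|+\e\|\cG F\|_{L^2}\big),\]
and is uniquely solvable. The last claim follows from $\cG\chi=0$ and $\cA\chi=1$. The other estimates follow from \eqref{Gb} and from $\|\jp y^2\psi_R\cV w\|_{H^1}\prec R^{1/2}\|w\|_{W^{1,\infty}}$.
\end{proof}

\section{The self-similar profile}\label{s4}

We now tie $b$ to the size of the radiation, by setting
\[ b:=\mu\,\delta^2/\e,\qquad\mu\in[1,10].\]
By Proposition \ref{sol}(iii), $0<b\leq e^{-1/\e}$. So any positive power of $b$ absorbs the losses allowed in $\prec$.

\subsection{The nonlinear estimate}

We first solve \eqref{PQ} up to two Lagrange multipliers. The unknowns are $(h,A,g)$, and we put
\[ W:=W_{|A|^2/b},\qquad v:=P^{-1}g,\qquad z:=AW+v,\qquad Q:=Q_0+h+z,\]
\[ \cN:=N(Q)-N(Q_0)-N(z)-ib\Lambda Q_0,\qquad\cR:=\cN-\cV(h+AE).\]
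Consider the system
\begin{align}
Lh+A\chi&=\psi_R\cV(h+AE)+\delta\chi+\psi_R\cR+\lambda_1e_1+\lambda_2e_2,\qquad\re(h,e_j)=0,\label{sys1}\\
g&=(1-\psi_R)\cN+N(z)-N(AW)-A\mathcal E-ib\Lambda h.\label{sys2}
\end{align}
Adding these two equations to those of $Q_0$ and $AW$, we see that they imply
\begin{equation}\label{lagr}
PQ=N(Q)+\lambda_1e_1+\lambda_2e_2 .
\end{equation}
Let $(h_0,A_0)$ be given by Lemma \ref{local} with $F=\delta\chi$. Then $A_0=\delta(1+O(\e^{1/2}))$, $\|h_0\|_{H^2}\prec b^{1/2}$ and $\tn{h_0}\prec b^{1/4}$. Let $\cB$ be the closed unit ball centred at $(h_0,A_0,0)$ for the norm
\[ \max\big\{b^{-0.52}(\|h\|_{H^2}+|A|),\ b^{-0.22}\tn h,\ b^{-6/5}\|g\|_X\big\}.\]
In this ball, $A=\delta(1+o(1))$ and $|A|^2/b\lesssim\e$.

\begin{prop}\label{fixed}
For small $\e$, the system \eqref{sys1}--\eqref{sys2} has a unique solution in $\cB$. It depends continuously on $(\e,\mu)$.
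\end{prop}

\begin{proof}
Given a point of $\cB$, let $(h',A')$ be given by Lemma \ref{local} with $F=\delta\chi+\psi_R\cR$, and let $g'$ be the right-hand side of \eqref{sys2}. We show that this map is a contraction of $\cB$.

For a positive function $m$, write $F=O^*(m)$ if $|F|\prec m$ and
\[ \partial_yF=m\,\big(F_1+R^{-1}\jp yF_2\big),\qquad\|F_1\|_{L^\infty}+\|F_2\|_{L^2}\prec1 .\]
This notation is compatible with products. By Proposition \ref{sol} and Lemmas \ref{resolv} and \ref{wkb},
\begin{equation}\label{sizes}
\begin{gathered}
Q_0,\ \Lambda Q_0,\ h=O^*(\jp y^{-1}),\qquad h,\ z=O^*(b^{1/2}),\qquad v=O^*(b^{8/15}),\\
A(W-E)=O^*\big(b^{1/2}\min(1,b\jp y^2)\big)=O^*(b\jp y).
\end{gathered}
\end{equation}
Now $\cR$ is the sum of $\cV(v+A(W-E))-ib\Lambda Q_0$ and of cubic terms. Each of these has one factor among $Q_0,h$ and two factors among $h,z$, up to conjugation. So
\begin{equation}\label{RN}
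\cR=O^*\big(b^{8/15}\jp y^{-2}+b\jp y^{-1}\big),\qquad\cN=O^*\big(b^{1/2}\jp y^{-2}+b\jp y^{-1}\big).
\end{equation}
Since $R=b^{-1/2}$, it follows that
\[ \|\jp y\psi_R\cR\|_{H^1}\prec b^{8/15},\qquad\|\jp y^2\psi_R\cR\|_{H^1}\prec b^{1/4},\qquad\|(1-\psi_R)\cN\|_{H^1}\prec b^{5/4}.\]
By Lemma \ref{local}, $\|h'-h_0\|_{H^2}+|A'-A_0|\prec b^{8/15}$ and $\tn{h'-h_0}\prec b^{1/4}$. In $g'$, we have $\|A\mathcal E\|_X\lesssim b^{3/2}$ and $\|b\Lambda h\|_X\lesssim b^{1.22}$. All these bounds are better than required, by a positive power of $b$.

It remains to estimate $N(z)-N(AW)$, and here no power of $1/\e$ may be lost. Up to conjugation, it is a sum of terms $z_1z_2v$ with $z_i\in\{AW,v\}$. We have $\|z_i\|_{L^\infty}\lesssim|\delta|\lesssim(\e b)^{1/2}$ and $\|z_i\|_X\lesssim\e^{1/2}$. By \eqref{alg} and Lemma \ref{resolv},
\[ \|z_1z_2\Pi v\|_X\lesssim\delta^2\|v\|_X+|\delta|\e^{1/2}\|\Pi v\|_{L^\infty}\lesssim\e\|g\|_X .\]
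On the other hand $\|(1-\Pi)v\|_{H^1}\lesssim\|v\|_X$, and $W$ is bounded in $W^{1,\infty}$. Hence
\[ \|z_1z_2(1-\Pi)v\|_{H^1}\lesssim\delta^2\|v\|_X+|\delta|\,\|\partial_yv\|_{L^2}\|(1-\Pi)v\|_{L^\infty}\lesssim(\e+b^{1/30})\|g\|_X .\]
Thus $\cB$ is mapped into itself.

Now take two points of $\cB$ at distance $\Delta$. The corresponding values of $\nu=|A|^2/b$ satisfy $|A||\nu-\tilde\nu|\lesssim\e|A-\tilde A|$. By the last statement of Lemma \ref{wkb}, the differences of $h$, $v$, $AW$, $A(W-E)$ and $A\mathcal E$ obey the bounds used above, multiplied by $\Delta$. All our expressions are polynomial in these quantities, so the map has Lipschitz constant $O(\e)$. For a fixed argument it is continuous in $(\e,\mu)$, since $\cG$ and $P^{-1}$ are strongly continuous in the parameters. Hence so is its fixed point.
\end{proof}

\subsection{Balance of mass and momentum}

We now choose $\e$ and $\mu$ so that $\lambda_1=\lambda_2=0$. Let
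\[ U:=Q_0+h+AE,\qquad I_j:=\im(\lambda_1e_1+\lambda_2e_2,D^jU),\quad j=0,1 .\]
By Proposition \ref{sol}(i), after moving $D-1$ onto $e_1$ and $e_2$, the matrix of the linear map $(\lambda_1,\lambda_2)\mapsto(I_0,(I_1-I_0)/\e)$ is $\sqrt\kappa\operatorname{diag}(\int S^2,\int S'^2)+O(\e)$. So it suffices to achieve $I_0=I_1=0$.

\begin{lemma}\label{flux}
For $j=0,1$, we have $\big|2I_j-(-r)^jL'(-r)|A|^2-(\alpha+j-1)\,b\,m_j\big|\prec b^{31/30}$.
\end{lemma}

\begin{proof}
Let $F:=N(Q_0)+\psi_R\cN$ and $q:=Q_0+h$. By \eqref{sys1}, $Lq+A\chi=F+\lambda_1e_1+\lambda_2e_2$. We pair this identity with $D^jU$. The number $(Lq,D^jq)$ is real. The Fourier transform of $Lq$ is H\"older continuous and vanishes at $-r$, so $(Lq,D^jE)=(q,D^j\chi)$, and the two cross terms are conjugate to each other. By \eqref{flux0},
\[ \im(F,D^jU)+I_j=\tfrac12(-r)^jL'(-r)|A|^2 .\]
Plancherel's formula gives $\re(\Lambda Q_0,D^jQ_0)=\frac12(\alpha+j-1)m_j$. So we have to prove that
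\begin{equation}\label{goal}
\big|\im(F,D^jU)+b\re(\Lambda Q_0,D^jQ_0)\big|\prec b^{31/30}.
\end{equation}

We first replace $U$ by $Q=U+v+A(W-E)$. By \eqref{RN}, $|\psi_R\cN|\prec b^{1/2}\jp y^{-2}$. With \eqref{sizes}, this gives
\[ |(\psi_R\cN,D^j(Q-U))|\prec b^{\frac12+\frac8{15}}=b^{31/30},\qquad|(N(Q_0),D^jA(W-E))|\prec b^{3/2}|\log b| .\]
For the last error term, we use the equations of $Q_0$ and $v$:
\[ (N(Q_0),D^jv)=(D^jQ_0,\,g-ib\Lambda v)+\delta\,(D^j\chi,v).\]
The Fourier transforms of $D^jQ_0$ and $\Lambda^*D^jQ_0$ are $\prec1$ in $L^\infty$. So this is $\prec\|g\|_X+b\|v\|_X+|\delta|\|v\|_{L^\infty}\prec b^{31/30}$.

Next, we write
\[ F=\psi_RN(Q)-\psi_RN(z)+(1-\psi_R)N(Q_0)-ib\psi_R\Lambda Q_0,\]
and recall that $Q=O^*(\jp y^{-1}+b^{1/2})$. The quantity $\im(\psi_RN(Q),D^jQ)$ vanishes if $j=0$. If $j=1$, it equals $-\frac14\int\psi_R'|Q|^4$, whose modulus is $\prec b^2$. The second and third terms of $F$ contribute $\prec b^{3/2}|\log b|$. In the fourth one, replacing $Q$ by $Q_0$ and $\psi_R$ by $1$ costs at most as much. This proves \eqref{goal}.
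\end{proof}

By Lemma \ref{flux} and Proposition \ref{sol}(ii),
\[ I_0=\frac{\delta^2}2\big(L'(-r)-4\kappa(1-\alpha)\mu+o(1)\big).\]
In view of \eqref{rstar}, and since $4\kappa\approx0.31$, we have $I_0>0$ for $\mu=1$ and $I_0<0$ for $\mu=10$. In the combination $I_1+rI_0$, the amplitude $A$ disappears:
\[ I_1+rI_0=\frac{b\,m_0}2\Big(\alpha\frac{m_1}{m_0}-(1-\alpha)r+O(\e^3)\Big)=\frac{b\,m_0}2\big(\Gamma(\alpha)-c(\alpha)\e^2+O(\e^3)\big).\]
Here, with $r$ and $L$ taken at $\e=0$, and using $\partial r/\partial\Omega=1/L'(-r)$,
\[ \Gamma(\alpha):=\alpha-(1-\alpha)r,\qquad c(\alpha):=\frac{(1-\alpha)\kappa}{L'(-r)}-\frac{\alpha(2-\alpha)}6 .\]
By \eqref{rstar}, $\Gamma(\alpha_*)=0$ and $c(\alpha_*)=\frac16\alpha_*(1-2\alpha_*)>0$. Since $r\mapsto r^\alpha+\alpha r$ is increasing, $\Gamma(\alpha)$ has the sign of $\alpha^\alpha(1-\alpha)^{1-\alpha}-1+2\alpha$. It is therefore positive for $\alpha>\alpha_*$.

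Fix $\alpha>\alpha_*$, close to $\alpha_*$, and let $\e_0:=(\Gamma(\alpha)/c(\alpha))^{1/2}$, which is small. Then $I_1+rI_0$ is positive for $\e=\e_0/2$ and negative for $\e=2\e_0$. By the Poincar\'e--Miranda theorem, $I_0$ and $I_1+rI_0$ have a common zero in $[\e_0/2,2\e_0]\times[1,10]$. For these parameters, \eqref{lagr} provides a solution $Q\in X$ of \eqref{PQ}. It is not zero, because $Q(0)\sim\e\sqrt{2\kappa}$.

\subsection{Smoothness}

From now on $\alpha$, $\e$ and $b$ are fixed. We translate $Q$ and $P$ by $\alpha/b$, so that $Q$ solves \eqref{prof}. At the point $\alpha/b$ we had $|Q_0|+|h|\prec b$ and $|z|\lesssim|\delta|$. So, after the translation,
\begin{equation}\label{small0}
|Q(0)|^2\lesssim\e b .
\end{equation}
Equation \eqref{prof} expresses $ib\,yQ'$ in terms of $Q$, $N(Q)$ and $|D|^\alpha Q$. The operator $|D|^\alpha$ is pseudolocal, of order $\alpha<1$. So we gain $1-\alpha$ derivatives at a time away from the origin, and $Q'\in H^\infty(\{|y|\geq\rho\})$ for every $\rho>0$.

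By \eqref{small0}, there is $\psi_0\in\mathcal C_c^\infty$, equal to $1$ near $0$, such that $f:=\psi_0Q$ satisfies $\|f\|_{L^\infty}^2\leq b/100$. We have $Pf=N(f)+F$, where
\[ F=ib\,y\psi_0'Q-[|D|^\alpha,\psi_0]Q+(\psi_0-\psi_0^3)N(Q)\in H^\infty .\]
Assume that $f\in H^k$ for some $k\geq1$. Then $g:=\partial^kf\in L^2$ solves
\[ (P+ikb)g=2|f|^2g+f^2\bar g+F_k,\qquad F_k\in H^1 .\]
The operator $g\mapsto2|f|^2g+f^2\bar g$ has norm at most $b/10$ on $L^2$. The same is true on $H^1$ with the norm $K\|g\|_{L^2}+\|g'\|_{L^2}$, if $K$ is large. By Lemma \ref{resolv}, $g$ is given by a Neumann series which converges in $H^1$. Hence $f\in H^{k+1}$, and by induction $Q\in\dot H^k$ for every $k\geq1$. This proves the first part of Theorem \ref{profile}.

\section{From the profile to blow-up}\label{s5}

In this section, constants may depend on the profile. For $t<0$, define $\tau$ and $\lambda$ by $\lambda=e^{b\tau}=(-\alpha bt)^{-1/\alpha}$. To a function $u(t,x)$ on the line, periodic or not, we associate
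\[ u^\sharp(\tau,y):=\lambda^{-\alpha/2}e^{i\Omega\tau}u(t,y/\lambda).\]
Equation \eqref{eq} becomes $\partial_\tau u^\sharp=B_0u^\sharp-iN(u^\sharp)$, with $B_0:=-b\Lambda+i(\Omega-|D|^\alpha)$, and $Q$ is a stationary solution.

\subsection{The linearized flow}

Let $q_*:=\|\hat Q\|_{L^1}$, and fix an integer $j\geq48q_*^2/b$. Let $w(\xi):=(1+|\xi|/R_0)^j$, with $R_0$ so large that $\int w|\hat Q|\leq2q_*$. Denote by $\cM$ the Banach algebra of functions whose Fourier transform is a measure with $\|f\|:=\int w\,d|\hat f|<\infty$. It contains the smooth periodic functions of any period. Let $\cM_0$ be the closed ideal of those $f$ for which $\hat f\in L^1$. Solving the transport equation on the Fourier side gives, for $\tau\geq0$,
\begin{equation}\label{free}
\|e^{\tau B_0}f\|=e^{-\alpha b\tau/2}\int w(e^{-b\tau}\xi)\,d|\hat f|\leq e^{-\alpha b\tau/2}\|f\| .
\end{equation}
Put $Vf:=-i(2|Q|^2f+Q^2\bar f)$, and consider $B:=B_0+V$ on the real Banach space $\cM_0$.

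\begin{lemma}\label{dich}
There are arbitrarily small $\beta>0$ with the following property. There is a finite rank projection $\Pi_u=I-\Pi_s$ commuting with $e^{\tau B}$, on whose range $e^{\tau B}$ is invertible, and such that
\[ \|e^{\tau B}\Pi_s\|\lesssim e^{-\beta\tau},\qquad\|e^{-\tau B}\Pi_u\|\lesssim e^{\beta\tau}\qquad(\tau\geq0).\]
\end{lemma}

\begin{proof}
Split $V=V_1+V_2$, with $V_1:=V\mathbf 1_{|D|\leq R_0}$. The translates of a function of $L^1(w)$ by $\xi\in[-R_0,R_0]$ form a compact set, so $V_1$ is compact. Next, $\xi w'\geq\frac j2w$ for $|\xi|\geq R_0$, and $\|V\|\leq12q_*^2$. The computation leading to \eqref{free} then gives
\[ \int_0^\infty e^{\alpha b\tau/2}\|V_2e^{\tau B_0}f\|\,d\tau\leq\frac{24q_*^2}{jb}\|f\|\leq\frac12\|f\| .\]
Summing the Dyson series, we get $\|e^{\tau(B_0+V_2)}\|\leq2e^{-\alpha b\tau/2}$.

A compact perturbation of the generator does not change the essential growth bound of a semigroup \cite[Section IV.2]{EN}. So, after complexification, the spectrum of $e^B$ outside the closed disc of radius $e^{-\alpha b/2}$ consists of isolated eigenvalues of finite multiplicity. Choose $\beta<\alpha b/2$ such that the circle of radius $e^{-\beta}$ avoids the spectrum. We take for $\Pi_u$ the spectral projection associated with the exterior of this circle.
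\end{proof}

We fix such a $\beta$, with $\beta\leq b/40$. By density, $\Pi_u$ has a linear right inverse $J$, defined on the range of $\Pi_u$, with values in the Schwartz class.

\subsection{End of the proof of Theorems \ref{main} and \ref{profile}}

Take $\psi_0,\psi_1,\psi_2\in\mathcal C_c^\infty(-\pi,\pi)$, with $\psi_0=1$ near $0$, and $\psi_{i+1}=1$ on $\supp\psi_i$. Let $\cP$ be the periodization $\cP f=\sum_nf(\cdot+2\pi n)$ in the case of the torus, and the identity in the case of the line. We look for
\[ u=\cP(\psi_2U)+z,\]
where $U$ lives on the line, and $z$ lives on the same space as $u$. Set
\[ U^o:=(1-\psi_0)U,\qquad\mathcal CU:=|D|^\alpha\cP(\psi_2U)-\cP(\psi_2|D|^\alpha U).\]
We have $u=U+z$ on $\supp\psi_1$, and $U=U^o$ wherever $\psi_1\neq1$. So $u$ solves \eqref{eq} provided that
\begin{align}
i\partial_tU&=|D|^\alpha U+N(U)+\psi_1\big(N(U+z)-N(U)\big),\label{inner}\\
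i\partial_tz&=|D|^\alpha z+\mathcal CU+(1-\cP\psi_1)N\big(\cP(\psi_2U^o)+z\big)-\cP\big((\psi_2-\psi_1)N(U^o)\big).\label{outerz}
\end{align}

We estimate these terms in the self-similar variables, for $\lambda\geq1$. The Fourier transform, or Fourier series, of $\cP(\psi_iU)$ is $k\mapsto\int\hat\psi_i(k-\xi)\hat U(\xi)d\xi$. That of $\mathcal CU$ has, for $i=2$, the additional factor $|k|^\alpha-|\xi|^\alpha$ under the integral, whose modulus is at most $|k-\xi|^\alpha$. Since $w(k/\lambda)\leq w(\xi/\lambda)w(k-\xi)$, the rescaled operators $\cP(\psi_i\,\cdot)$ and $\mathcal C$ are uniformly bounded from $\cM_0$ to $\cM$. The change of time variable multiplies $\mathcal C$ by $\lambda^{-\alpha}$. The rescaled cutoffs are bounded in $\cM$.

We also need the decay of $Q$. By \eqref{prof}, $\xi\partial_\xi\hat Q\in L^1(w)$, while $\int_{|\xi|\leq\rho}|\hat Q|\lesssim\rho^{1/20}$ because $Q\in\dot H^{9/20}$. Splitting at $|\xi|=2|\eta|^{1/2}$ when $\eta$ is small, we find that $\|\hat Q-\hat Q(\cdot-\eta)\|_{L^1(w)}\lesssim|\eta|^{1/40}w(\eta)$. As $\int\hat\psi_i=1$, this gives
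\begin{equation}\label{tail}
\|(1-\psi_i(\cdot/\lambda))Q\|\lesssim\lambda^{-1/40}\leq e^{-\beta\tau}.
\end{equation}

Write $U^\sharp=Q+v$ and $z^\sharp=Z$. The system \eqref{inner}--\eqref{outerz} takes the form
\[ \partial_\tau v=Bv+F_1,\qquad\partial_\tau Z=B_0Z+F_2,\]
where $F_1\in\cM_0$. As long as $\|v\|,\|Z\|\leq1$,
\[ \|F_1\|\lesssim\|v\|^2+\|Z\|,\qquad\|F_2\|\lesssim e^{-\alpha b\tau}+\big(e^{-\beta\tau}+\|v\|+\|Z\|\big)^3 .\]
The corresponding Lipschitz estimates hold too, since all the terms are polynomial. For large $\tau_0$, we consider the integral equations
\begin{align*}
v(\tau)&=e^{(\tau-\tau_0)B}\Pi_sv_0+\int_{\tau_0}^\tau e^{(\tau-\tau')B}\Pi_sF_1\,d\tau'-\int_\tau^\infty e^{(\tau-\tau')B}\Pi_uF_1\,d\tau',\\
Z(\tau)&=\int_{\tau_0}^\tau e^{(\tau-\tau')B_0}F_2\,d\tau',\qquad\text{where}\quad v_0:=-J\int_{\tau_0}^\infty e^{(\tau_0-\tau')B}\Pi_uF_1\,d\tau' .
\end{align*}
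The equation for $Z$ is understood as Duhamel's formula for $z$ in the original variables, where the period is fixed.

We work in the unit ball for the norm $\sup_{\tau\geq\tau_0}\max(e^{\beta\tau}\|v\|,e^{2\beta\tau}\|Z\|)$, among pairs such that $U$ and $z$ are continuous in time with values in $\cM$. In this ball, $\|F_1\|\lesssim e^{-2\beta\tau}$ and $\|F_2\|\lesssim e^{-3\beta\tau}$, because $4\beta\leq\alpha b$. By Lemma \ref{dich} and \eqref{free}, the right-hand sides have norm and Lipschitz constant $O(e^{-\beta\tau_0})$. So there is a fixed point. It satisfies $v(\tau_0)=v_0$ and $Z(\tau_0)=0$.

We have obtained a solution $u$ of \eqref{eq} on $[t_0,0)$, where $t_0$ corresponds to $\tau_0$, and it is continuous with values in the Wiener algebra. The function $Q+v_0$ is smooth, so $u(t_0)=\cP(\psi_2U(t_0))$ belongs to $\mathcal C^\infty(\T)$, or to $\mathcal C^\infty_c(\R)$. Uniqueness holds in the Wiener algebra, and $\|u\|_{L^\infty}$ is locally bounded on $[t_0,0)$. Hence $u$ coincides on this interval with the $H^\infty$ solution issued from $u(t_0)$. By \eqref{tail},
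\[ u(t,x)=\lambda^{\alpha/2}e^{-i\Omega\tau}\big(Q(\lambda x)+O(e^{-\beta\tau})\big),\]
uniformly for $|x|\leq\pi$ in the periodic case, and uniformly on $\R$ otherwise. After a translation in time, with $T:=-t_0$, this is the asymptotic formula of Theorem \ref{profile}. It gives
\[ \|u(t)\|_{L^\infty}\sim\|Q\|_{L^\infty}\big(\alpha b(T-t)\big)^{-1/2}.\]

Finally, let $s>s_c$, and let $n\geq s$ be an integer. Since $Q$ is not a polynomial, there is $\phi\in\mathcal C_c^\infty$ with $(Q,\phi^{(n)})\neq0$. The function $\phi_\lambda:=\lambda\phi^{(n)}(\lambda\,\cdot)$ satisfies $\|\phi_\lambda\|_{H^{-s}}\lesssim\lambda^{1/2-s}$, and $|(u(t),\phi_\lambda)|\gtrsim\lambda^{\alpha/2}$ for large $\lambda$. Hence $\|u(t)\|_{H^s}\gtrsim\lambda^{s-s_c}$, and both theorems are proved.\qed

\section*{Appendix}
\appendix

\section{Some comments on the value $\alpha_*$}\label{app}

This appendix is heuristic, and is not used in the proofs. It adapts to general $\alpha$ the kind of balance argument found in \cite{RNZ}.

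Consider a small soliton of mass $M$ and frequency $\xi$, which radiates at the frequency $-r\xi$. The conservation of momentum reads $d(M\xi)=-r\xi\,dM$, so that $\xi$ is proportional to $M^{-(1+r)}$. The scale-invariant size of the soliton is $\e\approx M\xi^{1-\alpha}$. Along the cascade, it behaves like
\[ \xi^{\,1-\alpha-\frac1{1+r}}=\xi^{-\Gamma(\alpha)/(1+r)} .\]
For $\alpha>\alpha_*$, a very small soliton therefore weakens as its frequency grows. Its radiation fades exponentially, and one expects only a logarithmic growth of the Sobolev norms on the line. For $\alpha<\alpha_*$, it strengthens until it leaves the perturbative regime.

The correction $-c(\alpha)\e^2$ computed in Section \ref{s4} favours the strengthening. When $\alpha$ is slightly larger than $\alpha_*$, the two effects balance at $\e\approx\e_0$, and this equilibrium is the profile of Theorem \ref{profile}. The picture suggests that this blow-up is unstable. It also suggests that the profiles continue, with growing amplitude, towards the energy-critical exponent $\alpha=\frac12$. We do not know how to prove this, and whether \eqref{eq} blows up for every $\alpha<\frac12$ remains open.

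\end{document}
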